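\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathcal{E}}

\title{On TQFT representations of mapping class groups at composite levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the $SU(2)$-TQFT representations of mapping class groups at a primitive $4p$-th root of unity, without assuming that $p$ is prime. For every odd $p$ and every genus $g\ge 3$, we show that they are irreducible for all boundary colors. For closed surfaces of genus $g\ge2$ and every $p$, we show that the number of irreducible summands equals the number of ADE Dynkin diagrams with Coxeter number $p$. This proves a conjecture of Andersen and Fjelstad.
\end{abstract}

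\section{Introduction}

Fix an integer $p\ge3$, the \emph{level}, and a primitive $4p$-th root of unity $A$. To a surface of genus $g$ whose boundary components carry colors $\vec c$ from $\{0,\dots,p-2\}$, the $SU(2)$-TQFT assigns a projective representation $V_{g;\vec c}$ of the mapping class group. We write $V_g$ if the surface is closed. The first question about these representations is whether they are irreducible.

When $p$ is an odd prime, the answer is known. Roberts \cite{R} proved irreducibility for closed surfaces, Gilmer and Masbaum \cite{GM} treated one boundary component, and Kuperberg and Ming \cite{KM} treated all surfaces and all colors. Recently, Detcherry, Godfard and Santharoubane \cite{DGS} proved that the $SO(3)$ representations have dense image for $g\ge 3$ and prime $p\ge5$. The irreducibility proofs use the fact that, at prime level, the eigenvalue of a Dehn twist determines the color of its curve. At composite level this fails in general, and the eigenvalues can have large multiplicity.

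Much less is known at composite level. Korinman \cite{Kor} decomposed $V_2$ when $p$ is twice an odd prime, the square of an odd prime, or a product of two distinct odd primes, with partial results in higher genus. Koberda and Santharoubane \cite{KS} proved irreducibility at every level if one of the boundary colors is $1$, and noted that the problem is open for closed surfaces. In the other direction, $V_g$ splits into two pieces for even $p\ge6$ \cite{BHMV,AF}, and Andersen and Fjelstad \cite{AF} found a third piece for $p=12,18,30$. They conjectured that for $g\ge2$ and large even $p$ there is no further decomposition.

In this paper, we first remove the primality hypothesis from the theorem of Kuperberg and Ming in genus at least three.

\begin{theorem}\label{boundary}
Let $p\ge3$ be any odd integer and let $g\ge3$. Then $V_{g;\vec c}$ is irreducible for every number of boundary components and every admissible coloring $\vec c$.
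\end{theorem}

For closed surfaces we solve the problem at every level.

\begin{theorem}\label{closed}
Let $p\ge3$ and $g\ge2$. Then $V_g$ is a direct sum of pairwise inequivalent irreducible representations, and their number is
$$\begin{cases}
1&\text{if $p$ is odd or $p=4$},\\
3&\text{if $p=12,18,30$},\\
2&\text{otherwise}.
\end{cases}$$
This is the number of ADE Dynkin diagrams with Coxeter number $p$.
\end{theorem}

Thus the Andersen--Fjelstad conjecture holds, with no restriction on the size of $p$. For odd $p$ and even colors, the $SO(3)$ representation is a tensor factor of $V_{g;\vec c}$ \cite[Theorem 1.5]{BHMV}, so it is also irreducible in the range of both theorems. Some hypothesis on the genus is necessary: by \S\ref{torus}, $V_1$ is reducible whenever $p$ has a divisor $1<\delta<\sqrt p$. For surfaces with nonzero boundary colors, we do not settle the case of even $p$, or of composite $p$ and $g\le2$.

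As in \cite{R,KM}, we compare the decompositions given by intersecting curves. As in \cite{R,KS}, we recover curve operators from Dehn twists where we can, and as in \cite{Kor} we use the known decomposition in genus one. The new step is a descent. An eigenvector of a Dehn twist involves few colors of its own curve. By an uncertainty principle in the spirit of Donoho and Stark \cite{DS}, it is therefore spread out over the colors of a transverse curve. We use this to lower colors until a handle splits off, which reduces the problem to the torus.

Section 2 contains the background, and Section 3 treats the four-holed sphere and the torus. Theorem \ref{boundary} is proved in Sections 4 and 5, and Theorem \ref{closed} in Sections 6 and 7.

\section{Background}

Our reference for this section is \cite{BHMV}, where the theory is called $V_{2p}$. Throughout, $k=p-2$.

\subsection{The space $V_{g;\vec c}$}

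A \emph{color} is an integer in $[0,k]$. A triple of colors $(a,b,c)$ is \emph{admissible} if
$$|a-b|\le c\le a+b,\qquad a+b+c\le 2k,\qquad a+b+c\equiv0 \pmod 2.$$
Given a pants decomposition of a surface $\Sigma$ with boundary colors $\vec c$, the space $V(\Sigma;\vec c)=V_{g;\vec c}$ has a basis indexed by the colorings of the curves that are admissible on each pair of pants. We identify the curves with the edges of the dual graph. Cutting $\Sigma$ along disjoint curves writes $V(\Sigma;\vec c)$ as a direct sum, over their colors, of tensor products of the spaces of the pieces. A boundary component of color $0$ may be capped with a disk. We call $\vec c$ admissible if $V_{g;\vec c}\neq0$. For $g\ge1$ this holds exactly when $\sum c_i$ is even.

Different choices of $A$ give Galois conjugate representations, so we may take $A=-e^{i\pi/2p}$. Then there is an invariant inner product, for which the bases above are orthogonal.

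\subsection{Dehn twists and curve operators}

For a simple closed curve $\gamma$, let $P_\gamma^a$ be the orthogonal projection onto the summand where $\gamma$ has color $a$. The Dehn twist and the curve operator of $\gamma$ are
$$D_\gamma=\sum_a\theta_aP_\gamma^a,\qquad C_\gamma=-\sum_a2\cos\frac{\pi(a+1)}{p}\,P_\gamma^a,\qquad\text{where }\ \theta_a=e^{i\pi a(a+2)/2p}.$$
The eigenvalues of $C_\gamma$ distinguish the colors. The operators $D_\gamma$ generate the projective action of the mapping class group. We write $\E(\Sigma;\vec c)$ for their commutant, and $\E_g$ when $\Sigma$ is closed of genus $g$. These algebras are closed under adjoints. We will use the following two known facts.

\begin{theorem}[{\cite[Proposition 3.2]{KS}}]\label{skein}
For $g\ge 2$ and admissible $\vec c$ with some $c_i\ne0$, the curve operators generate $\operatorname{End}(V_{g;\vec c})$.
\end{theorem}

Let $F$ be a four-holed sphere with boundary colors $a_1,\dots,a_4$, and suppose $V(F)$ has dimension $N+1\ge1$. A \emph{channel} is an essential non-peripheral simple closed curve in $F$. Two channels are \emph{adjacent} if they meet twice. If $t$ separates $a_1,a_2$ from $a_3,a_4$, then its $N+1$ colors run in steps of $2$
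\begin{equation}\label{range}
\text{from }\max(|a_1-a_2|,|a_3-a_4|)\text{ to }\min(a_1+a_2,\ a_3+a_4,\ 2k-a_1-a_2,\ 2k-a_3-a_4).
\end{equation}

\begin{lemma}[{\cite[\S3]{MP}}]\label{tri}
If $s$ and $t$ are adjacent, then $C_s$ is tridiagonal in the $t$-basis, and all entries next to the diagonal are nonzero.
\end{lemma}

Explicitly, put $[n]=\sin(\pi n/p)/\sin(\pi/p)$ and
$$R(a,b)=\Big[\tfrac{a+b-j}2\Big]\Big[\tfrac{a-b+j}2+1\Big]\Big[\tfrac{b-a+j}2+1\Big]\Big[\tfrac{a+b+j}2+2\Big].$$
The product of the two entries between the colors $j$ and $j+2$ is
$$(A^2-A^{-2})^4\,\frac{R(a_1,a_2)R(a_3,a_4)}{[j+1][j+2]^2[j+3]},$$
and by \eqref{range} every argument lies in $[1,p-1]$.

\subsection{Notations and conventions}

The \emph{support} of a vector or a subspace, in a given basis, is the set of colorings on which it has a nonzero component. Let $S$ be a piece obtained by cutting along some curves of a pants decomposition, and fix the colors of all curves not interior to $S$. The corresponding coordinate projection onto $V(S)$ commutes with the twists in $S$. So if $W$ is invariant under these twists, its image is invariant too. We call this image a \emph{slice} of $W$. Likewise, if $X\in\E(\Sigma;\vec c)$ and we fix such colors in the source and in the target, the resulting \emph{block} of $X$ commutes with the twists in $S$.

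If $\gamma$ is separating, then $P_\gamma^0XP_\gamma^0$ lies in the tensor product of the commutants of the two capped sides. If $\alpha$ is a nonseparating curve in a one-holed torus $T$, admissibility shows that
\begin{equation}\label{handle}
\text{color $0$ or $k$ on $\alpha$ forces color $0$ on $\partial T$.}
\end{equation}

A \emph{class} is a set of colors on which $\theta$ is constant. Let $K(N)$ be the largest size of a class contained in a progression $\{a,a+2,\dots,a+2N\}$. A color $a$ is \emph{small} if $a(a+1)<p$. In that case $\theta$ is injective on the colors in $[0,2a]$, because $2a(2a+2)<4p$. The colors $0$ and $1$ are always small.

\section{Two base cases}

\subsection{Sphere with four holes}

We begin with the arithmetic of classes.

\begin{lemma}\label{gaps}
If $\theta_a=\theta_{a'}$ with $a<a'$, then $a'=a+2w$ for an integer $w\ge2$ with $p\mid w(a+w+1)$. We call $w$ the gap. Moreover:
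\begin{enumerate}
\item[a)] The gap $2$ occurs only for $\{a,a'\}=\{k/2-2,k/2+2\}$. A class of size $K$ in $\{a,\dots,a+2N\}$ has $K-1<N/2$, unless $N=0$, or $N=2$ and the class is this pair.
\item[b)] If $p$ is odd, then the gaps $2$ and $4$ do not occur, and
$$K(N)-1\le \frac N3,\qquad K(N)-1\le\frac{2N+3}9,\qquad K(8)\le2.$$
\end{enumerate}
\end{lemma}

\begin{proof}
The hypothesis says that $(a+1)^2\equiv(a'+1)^2\pmod{4p}$. Hence $a'=a+2w$ and $p\mid wz$, where $z=a+w+1$. Since $0<z<p$, we have $\gcd(w,p)>1$.

If $w=2$ then $z=p/2$. So the $K-1$ consecutive gaps of a class add up to at least $3(K-1)-1$. Thus $K-1\le(N+1)/3$, which gives a).

Let $p$ be odd. Then $w=3$ or $w\ge5$. If $w,w'$ are consecutive gaps in a class, then $z'=z+w+w'$, so $p$ divides $\operatorname{lcm}(w,w')(w+w')$. If $w=w'=3$, this gives $p\le9$, although two colors differ by $12$. If $\{w,w'\}=\{3,5\}$, it gives $p\le 15$, although two colors differ by $16$. Hence $w+w'\ge9$. Grouping the gaps in pairs gives b).
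\end{proof}

The next lemma is the uncertainty principle.

\begin{lemma}\label{spread}
Let $s,t$ be adjacent channels, and let $v\in V(F)$ be a nonzero vector whose $s$-support has at most $K$ elements. Then the $t$-support of $v$ meets the $K$ lowest $t$-colors, the $K$ highest $t$-colors, and every set of $2K$ consecutive $t$-colors.

In particular, these conclusions hold with $K=K(N)$ for the $t$-support of any nonzero invariant subspace.
\end{lemma}

\begin{proof}
There is a monic polynomial $Q$ of degree $K$ with $Q(C_s)v=0$. Number the $t$-colors $0,\dots,N$. By Lemma \ref{tri}, the $(i,j)$ entry of $Q(C_s)$ is zero for $|i-j|>K$ and nonzero for $|i-j|=K$. If the least index $i$ in the support of $v$ satisfied $i\ge K$, then coordinate $i-K$ of $Q(C_s)v$ would be nonzero. The same argument applies at the top. If $i<i'$ were consecutive in the support with $i'-i>2K$, then coordinate $i+K$ would be nonzero. This proves the first statement.

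A nonzero invariant subspace contains an eigenvector of $D_s$, whose $s$-support is a class.
\end{proof}

\begin{lemma}\label{lower}
Suppose that the boundary colors of $F$ lie in $[1,M]$. Let $W\subset V(F)$ be a nonzero invariant subspace and let $s,t$ be adjacent. Then either the $t$-support of $W$ contains a color less than $M$, or some boundary color is $2$ and the $s$-support of $W$ contains a color less than $M$.
\end{lemma}

\begin{proof}
Number the boundary so that the lowest $t$-color is $a_1-a_2$. Then $N\le a_2$ by \eqref{range}. Take an eigenvector of $D_s$ in $W$, with $s$-support of size $K$. By Lemma \ref{spread}, its $t$-support contains a color at most $a_1-a_2+2(K-1)$. By Lemma \ref{gaps}a), this is less than $a_1\le M$ unless $N=a_2=2$ and the $s$-support is $\{k/2-2,k/2+2\}$.

In the remaining case, $s$ pairs $a_2=2$ with another boundary color $a_j$, so the three $s$-colors are $a_j-2,a_j,a_j+2$. Hence $k/2=a_j\le M$, and $k/2-2<M$.
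\end{proof}

If $\theta$ is injective on the colors of two adjacent channels, then an operator commuting with their twists commutes with their curve operators. By Lemma \ref{tri} it is a scalar. At odd level one channel is enough.

\begin{lemma}\label{rigid}
Let $p$ be odd and let $s,t$ be adjacent. Let $Y$ be a nonzero map between the spaces of $F$ for two boundary colorings, not both one-dimensional. If $Y$ commutes with $C_s$ and $D_t$, then the two spaces have the same $t$-colors, and $Y$ is diagonal and invertible in the $t$-bases.

In particular, $V(F)$ is irreducible if $\theta$ is injective on the colors of some channel.
\end{lemma}

\begin{proof}
The entry $Y_{j',j}$ vanishes unless $\theta_j=\theta_{j'}$. Suppose $Y_{j',j}\ne0$, and suppose that $j'+\epsilon$ is a $t$-color of the target, where $\epsilon=\pm2$. Since the gaps $1$ and $2$ do not occur, $Y_{j'+\epsilon,j}=Y_{j'+2\epsilon,j}=0$. So the $(j'+\epsilon,j)$ entry of $C_sY$ is nonzero, by Lemma \ref{tri}. Comparing with $YC_s$ gives $Y_{j'+\epsilon,j+\eta}\ne0$ for some $\eta=\pm2$.

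Put $n=j+1$ and $n'=j'+1$. Subtracting the congruences $n'^2\equiv n^2$ and $(n'+\epsilon)^2\equiv(n+\eta)^2$ modulo $4p$ gives $p\mid n'-n$ if $\eta=\epsilon$, and $p\mid n'+n$ if $\eta=-\epsilon$. The latter is impossible, because $n+n'$ is even and $0<n+n'<2p$. Hence $j=j'$ and $Y_{j+\epsilon,j+\epsilon}\neq0$.

The same conclusion holds, by transposition, if $j+\epsilon$ is a $t$-color of the source. At least one of $j,j'$ has such a neighbor, and iterating proves the first statement. For the second, apply the first to the orthogonal projection onto a nonzero invariant subspace.
\end{proof}

\subsection{Torus}\label{torus}

The commutant in genus one is known \cite{GQ,CIZ}. Index the basis of $V_1$ by $n=a+1\in\{1,\dots,p-1\}$. For $\delta\mid p$, let $\Omega_\delta(m,n)$ be $1$ if $2\delta\mid m+n$ and $2p/\delta\mid m-n$, and $0$ otherwise. Then $\E_1$ is spanned by the matrices
$$E_\delta=\Omega_\delta-\Omega_{p/\delta},\qquad \delta\mid p,\quad\delta<\sqrt p.$$
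(The signs $(-1)^{m+n}$ in the skein-theoretic $S$-matrix do not matter, since these matrices preserve parity.) Note that $\Omega_\delta(n,n)=1$ exactly when $\delta\mid n$.

\begin{lemma}\label{genusone}
Let $Y\in\E_1$, and let $y(a)$ be its diagonal entry at the color $a$.
\begin{enumerate}
\item[a)] If $y(a)=0$ for all small $a$, then $Y=0$.
\item[b)] If $\gcd(a+1,p)=1$, then $y(a)=y(0)$.
\item[c)] If $p\in\{12,30\}$, $Y$ is positive semidefinite and $y(0)=y(1)=0$, then $Y=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Y=\sum\mu_\delta E_\delta$. If $\delta$ is least with $\mu_\delta\neq0$, then $\delta-1$ is small and $y(\delta-1)=\mu_\delta$. This gives a). In b), both sides equal $\mu_1$.

In c) we have $\mu_1=\mu_2=0$, and the column $n=1$ vanishes by positivity. For $p=12$, its entry at $m=7$ is $-\mu_3$. For $p=30$, its entries at $m=19$ and $m=11$ are $-\mu_3$ and $-\mu_5$. There are no other coefficients.
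\end{proof}

\section{The descent at odd level}

In this section and the next, $p$ is odd. We show that an invariant subspace has color $0$ on some nonseparating curve. The boundary colors may be large, so we use a spare handle to absorb them.

\begin{lemma}\label{middle}
Let $S$ be a two-holed torus with boundary colors $d$ and $c$, where $d\ge2$ is even. Let $\beta,\beta'$ cut $S$ into two pairs of pants, each containing one boundary component. The support of any nonzero invariant subspace contains colors $(m,m')$ on $(\beta,\beta')$ such that the even number $x=|m-m'|$ satisfies
$$x\le2K(d),\qquad\text{and}\qquad x<d\ \text{ if }d\le4.$$
\end{lemma}

\begin{proof}
Put $\ell=\min(c,d)$ and $h=k-\max(c,d)$. The admissible pairs are those with $m\equiv m'\pmod 2$, $|m-m'|\le\ell$ and $|m+m'-k|\le h$. Choose a pair in the support with $x$ minimal. We may assume $x=m-m'>0$. The number $y=m+m'-k$ is odd, hence nonzero.

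If $y<0$, replace $m'$ by $m'+2j$. If $y>0$, replace $m$ by $m-2j$. In either case the difference becomes $x-2j$, and the new pair is admissible exactly for $-j_-\le j\le j_+$, where
$$j_\pm=\tfrac12\min(\ell\pm x,\ h\pm|y|).$$
Cutting $S$ along the curve whose color is unchanged gives a four-holed sphere with $N=j_++j_-\le d$. Since $j_+>j_-$, we have $j_+>N/2$.

Let $U$ be the slice in this sphere. Its support contains $j=0$, and by minimality it contains no $j$ with $0<j<x$. If $j_+<x$, then $U$ misses the last $j_+$ colors. Lemmas \ref{spread} and \ref{gaps} would give $j_+\le K(N)-1\le N/3$, which is false. So $j_+\ge x$, and $U$ misses $x-1$ consecutive colors. Lemma \ref{spread} gives $x\le2K(d)$.

If $d=x=2$, then $K(N)=1$, so $U$ is the whole space by Lemma \ref{rigid}. This is impossible, as $U$ misses $j=1$.

If $d=x=4$, then $j_-=0$, $N=j_+=4$, and $U$ is supported on $j\in\{0,4\}$. Since the gap $4$ does not occur, $U$ contains the basis vector $j=0$. By Lemma \ref{spread}, this vector has all five colors in its support in an adjacent channel. These colors give at least three values of $\theta$, so $\dim U\ge3$. This contradicts $\dim U\le2$.
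\end{proof}

\begin{proposition}\label{euclid}
Let $\Sigma$ have genus $g\ge3$, and let $\Pi\subset\Sigma$ be a pair of pants with connected complement, bounded by interior curves $\gamma_1,\gamma_2,\gamma_3$. Let $W\subset V(\Sigma;\vec c)$ be invariant under the twist along every curve that is disjoint from at least two of the $\gamma_i$. If the support of $W$ contains a coloring that is even on all three $\gamma_i$, then $P^0_{\gamma_i}W\ne0$ for some $i$.
\end{proposition}

\begin{proof}
Among the even triples of colors on the $\gamma_i$ that occur in $W$, choose one with minimal sum. Renumber so that it is $a\le b\le d$ on $\gamma_1,\gamma_2,\gamma_3$, and suppose that $a>0$.

The complement of $\Pi$ has genus $g-2\ge1$. So it contains a two-holed torus $S$ with $\gamma_3$ as one boundary component. Applying Lemma \ref{middle} to a slice in $S$, we obtain a coloring in the support of $W$ with the same $a,b,d$, and with colors $m,m'$ on $\beta,\beta'$ as in that lemma. Let $x=|m-m'|$.

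Now take the slice in the four-holed sphere $F$ bounded by $\gamma_1,\gamma_2,\beta,\beta'$, in which $\gamma_3$ is a channel. The lowest color of this channel is $d_0=\max(b-a,x)$, and $N\le(a+b-d_0)/2$. By minimality, $d$ is the lowest color in the support of the slice. Lemma \ref{spread} gives
\begin{equation}\label{stuck}
d\le d_0+2(K(N)-1).
\end{equation}
If $d_0=b-a$, then $N\le a$ and $d\le b-a+2a/3<b$, which is false. So $d_0=x$ and $N\le d-x/2$. By \eqref{stuck} and Lemmas \ref{gaps}b) and \ref{middle},
$$5d\le7x+6,\qquad 9x\le4d+24.$$
Hence $d\le13$. For $d=2,4,6,8,10,12$, the same lemmas bound $x$ by $0,2,4,4,6,8$ respectively. The inequality $5d\le7x+6$ then leaves only
$$(d,x)=(4,2),\quad(6,4),\quad(12,8).$$
In the last case $N\le8$, so $K(N)\le2$, and \eqref{stuck} fails.

In the first two cases the slice misses the color $d_0$, so $V(F)$ is reducible. By Lemma \ref{rigid}, every channel contains a class of size two. The colors of $\gamma_3$ are even and lie in $[2,8]$ or in $[4,12]$. So its class is $\{2,8\}$, $\{4,10\}$ or $\{6,12\}$, and $p$ divides $18$, $24$ or $30$ respectively. Since $p$ is odd and colors are at most $p-2$, the class is $\{6,12\}$ and $p=15$.

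This forces $a=b=6$, $x=4$ and $12\le m+m'\le14$. Thus $\{m,m'\}$ is $\{4,8\}$ or $\{5,9\}$. By \eqref{range}, an adjacent channel has colors $2,4,\dots,10$ or $3,5,\dots,11$. But at $p=15$ the only classes of size two are $\{0,10\}$, $\{1,7\}$, $\{3,13\}$ and $\{6,12\}$, and neither range contains one. This contradiction shows that $a=0$.
\end{proof}

\section{Proof of Theorem \ref{boundary}}

If all boundary colors are $0$, the statement is part of Theorem \ref{closed}, whose proof is independent of this section. So assume that some $c_i\neq0$. We first show that the commutant acts by scalars once a handle splits off.

\begin{lemma}\label{scalar}
Let $g\ge3$ and $X\in\E(\Sigma;\vec c)$. There is a number $\lambda$ such that $P^0_{\partial T}XP^0_{\partial T}=\lambda P^0_{\partial T}$ for every one-holed torus $T\subset\Sigma$.
\end{lemma}

\begin{proof}
Let $\Sigma'$ be the capped complement of $T$, so that $X_T=P^0_{\partial T}XP^0_{\partial T}$ lies in $\E_1\otimes\E(\Sigma';\vec c)$. Fix a nonseparating curve $\alpha\subset T$. Let $X(a)\in\E(\Sigma';\vec c)$ be the diagonal block of $X_T$ at the color $a$ on $\alpha$. We claim that $X(a)$ is a scalar when $a\ge1$ is small.

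Let $\beta\subset\Sigma'$ be an essential non-peripheral curve. Suppose that $X(a)$ has a nonzero entry from the color $m$ to the color $\tilde m$ on $\beta$. Then $m\equiv\tilde m\pmod 2$. Take parallel copies $\beta,\beta'$ on the two sides of the cap, and regard them as curves in $\Sigma$. Let $F$ be the four-holed sphere bounded by $\alpha,\alpha,\beta,\beta'$, with channel $s=\partial T$. Then $X$ has a nonzero block
$$Y:V(F;a,a,m,m)\longrightarrow V(F;a,a,\tilde m,\tilde m).$$
On both sides the $s$-colors lie in $[0,2a]$, where $\theta$ is injective. So $Y$ commutes with $C_s$.

If both spaces are one-dimensional, then $m,\tilde m\in\{0,k\}$, and $m=\tilde m$ by parity. Otherwise, by Lemma \ref{rigid}, the two spaces have the same colors in an adjacent channel. By \eqref{range},
$$|a-m|=|a-\tilde m|,\qquad |k-a-m|=|k-a-\tilde m|.$$
If $m\ne\tilde m$, these give $m+\tilde m=2a=2(k-a)$, which is impossible since $k$ is odd. So $m=\tilde m$ in all cases, and $X(a)$ commutes with $C_\beta$. By Theorem \ref{skein}, $X(a)$ is a scalar $\lambda_a$.

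The mapping class group is transitive on the pairs $(T,\alpha)$, so $\lambda_a$ does not depend on the pair. Choose a second pair $(T',\alpha')$ disjoint from $T$. Consider the diagonal block of $X$ with colors $0,0,a,1$ on $\partial T,\partial T',\alpha,\alpha'$. It acts on $V_{g-2;\vec c}\ne0$ both as $\lambda_a$ and as $\lambda_1$. Hence $\lambda_a=\lambda_1$.

Finally, $X(0)=X(1)$ by Lemma \ref{genusone}b). So all small diagonal blocks of $X_T-\lambda_1$ vanish. Lemma \ref{genusone}a), applied to the first tensor factor, gives $X_T=\lambda_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{boundary}]
First we show that a nonzero invariant subspace $W$ has $P^0_{\partial T}W\ne0$ for some one-holed torus $T$. Choose three disjoint curves with connected complement, and colors on them that occur in $W$. If two of the colors are odd, replace one of those two curves by a band sum of them. Its color is necessarily even. Repeating if needed, we find two curves with connected complement and even colors. Together with a band sum they bound a pair of pants as in Proposition \ref{euclid}. That proposition and \eqref{handle} give the assertion.

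Suppose now that $W$ is proper. Let $Q$ be the orthogonal projection onto $W$, and let $\lambda$ be the number attached to $Q$ by Lemma \ref{scalar}. The previous paragraph, applied to $W$ and to $W^\perp$, gives $0<\lambda<1$. So $X=Q-\lambda$ is invertible, and
\begin{equation}\label{vanish}
P^0_{\partial T}XP^0_{\partial T}=0\qquad\text{for every one-holed torus }T.
\end{equation}

Choose $\Pi$ as in Proposition \ref{euclid}, and let $U\cong V_{g-2;\vec c}\neq0$ be the subspace where $\gamma_1,\gamma_2,\gamma_3$ all have color $0$. Any two of these three conditions imply the third. Hence $U$ and $X(U)$ have the invariance required in the proposition. Each $D_{\gamma_i}$ acts trivially on $X(U)\ne0$, so all colors of the $\gamma_i$ in its support are even. Therefore $P^0_{\gamma_i}X(U)\neq0$ for some $i$. By \eqref{handle}, this contradicts \eqref{vanish} for a one-holed torus $T$ containing $\gamma_i$.
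\end{proof}

\section{The descent for closed surfaces}

From now on $p\ge3$ is arbitrary and $\Sigma$ is closed of genus $g\ge2$.

\begin{lemma}\label{zero}
If $W\subset V_g$ is a nonzero invariant subspace, then $P_\gamma^0W\ne0$ for some essential separating curve $\gamma$.
\end{lemma}

\begin{proof}
By \eqref{handle}, it is enough to find color $0$ on any essential curve. Suppose there is none. Among all pants decompositions and all colorings in the support of $W$, minimize first the largest color $M$, and then the number of edges of color $M$.

An edge $e$ that is not a loop is a channel of a four-holed sphere with boundary colors in $[1,M]$. Choose two channels adjacent to $e$ and to each other. By Lemma \ref{lower}, we can replace $e$ by one of them, with a color less than $M$, and keep all other colors. By minimality, every edge of color $M$ is therefore a loop.

Take such a loop, and apply the replacement to the other edge at its vertex. The new coloring is still minimal, and the loop has become an edge of color $M$ that is not a loop. This is a contradiction.
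\end{proof}

For an operator, we must control the source and the target at once. Choose $g$ disjoint one-holed tori $T_i$, with nonseparating curves $\alpha_i\subset T_i$. Let $v_{a,b}$ be a unit vector with color $0$ on every $\partial T_i$ and colors $a,b,0,\dots,0$ on the $\alpha_i$. Put $v_a=v_{a,0}$. Up to a scalar, any two choices of $v_{a,b}$ differ by a mapping class.

\begin{lemma}\label{both}
Let $X\in\E_g$. Suppose that $Xv_a\ne0$, where either $a=0$, or $a=1$ and $p$ is even. Then $P_\gamma^0XP_\gamma^0\ne0$ for some essential separating curve $\gamma$.
\end{lemma}

\begin{proof}
Use the pants decomposition whose dual graph is a cycle of length $2g-2$ with alternate edges doubled. It has no loops and no separating edges. We may take $v_a$ to be the basis vector of the coloring $x$ that is $a$ on one doubled pair of edges and $0$ elsewhere.

Choose a coloring $y$ in the support of $Xv_a$ with minimal sum of colors. On each edge $e$ we have $\theta_{y(e)}=\theta_{x(e)}$. Since $\theta_0,\theta_1,\theta_2$ are distinct, $y(e)\ne2$, and $y(e)=0$ implies $x(e)=0$. If some $y(e)$ is $0$, we are done by \eqref{handle}. So assume that all $y(e)$ lie in $[1,M]$, with $M$ attained.

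Let $e$ be an edge with $y(e)=M$, and let $F$ be the four-holed sphere around $e$. Let $Y:V(F;x)\to V(F;y)$ be the block of $X$ determined by the colors of the other edges. If the boundary colors of $F$ in $x$ are $a,a,0,0$ in some order, or are all $0$, then $V(F;x)$ is one-dimensional. Lemma \ref{lower}, applied to the image of $Y$, then lowers $y(e)$, contrary to minimality.

The only other possibility is that $g=2$, $a=1$, and $e$ is the edge of the theta graph with $x(e)=0$. The other two edges then have $y$-colors $b,b'<M$, with $\theta_b=\theta_{b'}=\theta_1$. The block is
$$Y:V(F;1,1,1,1)\longrightarrow V(F;b,b,b',b').$$
Let $s$ be a channel adjacent to $e$ that separates $\Sigma$. Its colors are $0,2$ in the source and $0,2,\dots,2N$ in the target, where $N=\min(b,b',k-b,k-b')$. Since $b,b'$ are odd and $k$ is even, $N$ is odd.

Suppose $N=1$. The source is irreducible, because $\theta_0\neq\theta_2$, so $Y$ is injective. It sends the vector of $s$-color $0$ to a vector of $s$-color $0$, and we are done with $\gamma=s$.

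Suppose $N\ge3$, so that $p\ge8$. The $s$-support of $Yv_a$ consists of colors $2i$ with $\theta_{2i}\in\{\theta_0,\theta_2\}$, that is, with $i$ in
$$I=\{0\le i\le N:\ i(i+1)\equiv0\text{ or }2\pmod p\}.$$
We make two observations about $I$.
\begin{itemize}
\item Neither $2$ nor $3$ lies in $I$. Otherwise $p\in\{10,12\}$. At these levels $\theta_b=\theta_1$ forces $b\in\{1,k-1\}$, so $N=1$.
\item No two consecutive integers $i,i+1$ with $i\ge4$ lie in $I$. Otherwise $2(i+1)\equiv0$ or $\pm2\pmod p$, while $10\le 2(i+1)\le2N\le p-2$. So $2N=k$, and $b+1=p/2$ is even. Then $(p/2)^2\equiv4\pmod{4p}$ gives $p\mid4$.
\end{itemize}
Hence $|I|\le(N+1)/2$. By Lemma \ref{spread}, the $e$-support of $Yv_a$ contains a color at most
$$|b-b'|+N-1<\max(b,b')<M.$$
This contradicts the minimality of $y$.
\end{proof}

\section{Proof of Theorem \ref{closed}}

For $X\in\E_g$, put $\varphi_X(a,b)=\langle Xv_{a,b},v_{a,b}\rangle$. This is independent of the choice of tori, and it is symmetric in $a$ and $b$. For fixed $b$, the function $a\mapsto\varphi_X(a,b)$ is the diagonal of an element of $\E_1$. Write $\varphi_X(a)=\varphi_X(a,0)$. When $g=1$, let $\varphi_X(a)$ be the diagonal entry of $X$ at the color $a$.

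\begin{lemma}\label{relations}
Let $g\ge2$, let $X\in\E_g$ and $\varphi=\varphi_X$, and let $a,b$ be small.
\begin{enumerate}
\item[a)] $\varphi(a,b)=\varphi(\gcd(a,b))$.
\item[b)] $\varphi(a)=\varphi(1)$ if $a$ is odd, and $\varphi(a)=\varphi(2)$ if $a\ge2$ is even.
\item[c)] If $p$ is odd or $p=4$, then $\varphi(a)=\varphi(0)$.
\item[d)] If $p\ge8$ is even and $p\notin\{12,18,30\}$, then $\varphi(2)=\varphi(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Passing to the diagonal block with color $0$ on $\alpha_3,\dots,\alpha_g$, we may assume $g=2$. Two disjoint curves with connected complement cut $\Sigma$ into a four-holed sphere $F$. The diagonal block of $X$ at their colors $a,b$ acts on $V(F;a,a,b,b)$. Every channel has colors at most $2\max(a,b)$, where $\theta$ is injective. So this block is a scalar, and the scalar is $\varphi(a,b)$.

Now color the theta graph by an admissible triple $(a,b,c)$ of small colors. Any two of its three curves have connected complement. So the diagonal entry of $X$ at this coloring equals each of
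$$\varphi(a,b)=\varphi(a,c)=\varphi(b,c).$$
For small colors, the condition $a+b+c\le2k$ follows from the other admissibility conditions. Indeed, if the largest color is $M\ge2$, then $3M\le2M(M+1)-2\le2k$, and otherwise the sum is at most $2$.

The triple $(a,b,a-b)$ gives $\varphi(a,b)=\varphi(a-b,b)$ for $a\ge b$, and Euclid's algorithm gives a). For $a\ge2$, the triple $(a,a,2)$ gives $\varphi(a,a)=\varphi(a,2)$, and b) follows from a).

If $p$ is odd, Lemma \ref{genusone}b) gives $\varphi(a,0)=\varphi(a,1)$, which equals $\varphi(1)$ by a). If $p=4$, then $\E_1$ consists of scalars. This proves c).

For d), let $q$ be the least prime not dividing $p$. We claim that $q(q-1)<p$. For $q=3,5,7$, the hypotheses give $p\ge8$, $p\ge24$ and $p\ge60$ respectively. For $q\ge11$, the product of the primes below $q$ exceeds $q^2$, by Bonse's inequality. Thus $q-1$ is a small even color. By b) and Lemma \ref{genusone}b), $\varphi(2)=\varphi(q-1)=\varphi(0)$.
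\end{proof}

\begin{proposition}\label{detect}
Let $g\ge1$ and $X\in\E_g$. If $X\ne0$, then $\varphi_X(a)\ne0$ for some small $a$.
\end{proposition}

\begin{proof}
We use induction on $g$. The case $g=1$ is Lemma \ref{genusone}a), so let $g\ge2$.

First, the conclusion holds for any $Z\in\E_g$ such that $P_\gamma^0ZP_\gamma^0\neq0$ for an essential separating curve $\gamma$. Indeed, this operator lies in $\E_h\otimes\E_{g-h}$ with $0<h<g$. By induction, the functionals $\varphi(a)$ with $a$ small span the dual of each factor. So $\varphi_Z(a,b)\ne0$ for some small $a,b$, and Lemma \ref{relations}a) applies. It therefore suffices to find such a curve for $X$.

Take $Z=X^*X$. By Lemma \ref{zero}, applied to the image of $Z$, we have $P_\gamma^0Z\ne0$ for some essential separating $\gamma$. Since $Z$ is positive semidefinite, $P_\gamma^0ZP_\gamma^0\ne0$. By the previous paragraph,
$$\|Xv_a\|^2=\varphi_Z(a)\ne0\qquad\text{for some small }a.$$

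Suppose $p=18$. The only colors with $\theta=1$ are $0$ and $k$, so $Xv_a$ has only these colors on $\alpha_2$. By \eqref{handle}, $P^0_{\partial T_2}XP^0_{\partial T_2}\ne0$, as required.

Suppose $p\ne18$. Then we may take $a\in\{0,1\}$. This is automatic for $p\le6$, where $2$ is not small. It follows from Lemma \ref{genusone}c) for $p=12,30$, and from Lemma \ref{relations} for all other $p$. If $p$ is odd, we may take $a=0$ by Lemma \ref{relations}c). Lemma \ref{both} now provides the required curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
By Proposition \ref{detect}, an element $X\in\E_g$ is determined by the values of $\varphi_X$ on small colors. By Lemma \ref{relations}, these are determined by
\begin{itemize}
\item $\varphi_X(0)$, if $p$ is odd or $p=4$;
\item $\varphi_X(0),\varphi_X(1),\varphi_X(2)$, if $p=12,18,30$;
\item $\varphi_X(0),\varphi_X(1)$, for all other $p$.
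\end{itemize}
So $\dim\E_g$ is at most the number in the theorem.

For the lower bound we use \cite[Theorem 2]{AF}, which is stated for the quantum group construction of the same representations. It says that, for every $g\ge1$, the space $V_g$ is a direct sum of two nonzero subrepresentations if $k\ge4$ is even, and of three if $k=10,16,28$. The projections onto these summands therefore form a basis of $\E_g$. Since $V_g$ is unitary, the summands are irreducible and pairwise inequivalent.

Finally, the ADE diagrams with Coxeter number $p$ are $A_{p-1}$, together with $D_{p/2+1}$ for even $p\ge6$, and $E_6,E_7,E_8$ for $p=12,18,30$ respectively.
\end{proof}

\end{document}
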